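\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OQ}{\overline{\mathbb Q}}
\newcommand{\Qab}{\mathbb Q^{\mathrm{ab}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\cc}{\mathrm{cc}}
\newcommand{\EP}{\mathrm{EP}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}

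\title[Cyclotomic fields of definition]{Cyclotomic fields of definition for representations of reductive $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E50, 20G25, 20C08}

\begin{abstract}
Let $G$ be a reductive group over a non-archimedean local field whose residue field has $q$ elements. We prove that every square-integrable or elliptic $G$-representation with central character of finite order can be realized over a cyclotomic field. For essentially square-integrable representations we characterize all fields of definition.

We also prove that the exponents of a square-integrable representation with central character of finite order are roots of unity times powers of $q^{1/2}$. For this we establish Lusztig's conjecture that the labels of the Hecke algebra of any Bernstein block are integers. There are no restrictions on $G$ or on the local field.
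\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kazhdan, Solleveld and Varshavsky \cite{KSV} proved that a square-integrable or elliptic representation of a reductive $p$-adic group is defined over $\OQ$ as soon as its central character is. They also proved that $\Gal(\C/\Q)$ permutes the essentially square-integrable representations. Their arguments do not tell which algebraic numbers occur.

The local Langlands conjectures suggest an answer. After an unramified twist, a discrete L-parameter has finite image on the Weil group. Hence it is cyclotomic, and in its semisimplification the eigenvalues of Frobenius are roots of unity times powers of $q^{1/2}$. In this paper we prove the corresponding statements about representations, without assuming a local Langlands correspondence.

\subsection{Notations}
\begin{enumerate}
\item $F$ is a non-archimedean local field, with residue field of characteristic $p$ and cardinality $q$. We write $G=\mathcal G(F)$ for a connected reductive $F$-group $\mathcal G$.

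\item $A_G$ is the maximal split torus in the centre $Z(G)$, and $\fa_G=X_*(A_G)\otimes\R$. The compact subgroups of $G$ generate $G^1$, and $X_\nr(G)=\Hom(G/G^1,\C^\times)$.

\item Representations are smooth, and complex unless another field is named. The central character of $\pi$ is $\cc(\pi)$, and $\pi^\gamma$ is the conjugate of $\pi$ by $\gamma\in\Gal(\C/\Q)$. We say that $\pi$ can be realized over $E\subset\C$ if $\pi\cong\pi_E\otimes_E\C$ for an $EG$-representation $\pi_E$.

\item Square-integrable means irreducible, unitary and square-integrable modulo centre. Unramified twists of such representations are called essentially square-integrable.

\item For a parabolic subgroup $P=LU$, the functors $I_P^G$ and $r_P^G$ are normalized induction and restriction, $\delta_P$ is the modular character and $W_L=N_G(L)/L$. The exponents of $\pi$ are the central characters of the irreducible subquotients of the $r_P^G(\pi)$.

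\item For an irreducible $L$-representation $\sigma$, the group $L_\sigma$ is the intersection of the kernels of the $\chi\in X_\nr(L)$ with $\sigma\otimes\chi\cong\sigma$. It contains $Z(L)L^1$, and $\sigma\otimes\chi\cong\sigma$ if and only if $\chi$ is trivial on $L_\sigma$.

\item A cyclotomic field is a field $\Q(\zeta_N)$, and $\Qab$ is their union. It contains $\sqrt q$.

\item For a facet $\cF$ of the reduced Bruhat--Tits building, $G_\cF$ is its stabilizer. For $e\ge0$, $K_{\cF,e}$ is the open normal pro-$p$ subgroup $U_\cF^{(e)}$ of $G_\cF$ from \cite[\S I.2]{ScSt}. An irreducible representation has level $\le e$ if it has nonzero $K_{x,e}$-fixed vectors, for a fixed special vertex $x$. This holds for all large $e$.
\end{enumerate}

\subsection{Results} \

Our first goal is to replace $\OQ$ by $\Qab$ in \cite[Theorem 1.1]{KSV}.

\begin{theorem}\label{thm:A} \textup{(see Theorem \ref{thm:fields} and Corollary \ref{cor:elliptic})}
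\begin{enumerate}
\item Let $\pi$ be square-integrable of level $\le e$, with $\cc(\pi)$ of finite order. Then $\pi$ can be realized over $\Q(\zeta_N)$, where $N$ is the least common multiple of the exponents of the finite groups $G_\cF/K_{\cF,e}\ker\cc(\pi)$.
\item Every elliptic representation whose central character has finite order can be realized over a cyclotomic field.
\item Let $(\pi,V)$ be essentially square-integrable of level $\le e$, and let $E\subset\C$ be any subfield. Then $\pi$ can be realized over $E$ if and only if all the finite dimensional $G_\cF$-representations $V^{K_{\cF,e}}$ can.
\end{enumerate}
\end{theorem}

Part (1) is an analogue of Brauer's theorem on splitting fields of finite groups. Every irreducible representation has an unramified twist with central character of finite order, so Theorem \ref{thm:A} implies the $\OQ$-rationality from \cite{KSV}. Corollary \ref{cor:all} extends it to arbitrary irreducible representations.

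The field $\Qab$ cannot be made smaller. Indeed, a twist of the Steinberg representation of $PGL_n(F)$ by an unramified character of order $n$ needs $\zeta_n$. Nor is it enough that $\cc(\pi)$ takes values in $\Qab$. The twist of the Steinberg representation of $GL_3(F)$ by $2^{\mathrm{val}(\det)/3}$ has a rational central character, but it needs $2^{1/3}$.

For a cuspidal representation that is compactly induced from an open, compact modulo centre subgroup, $\Qab$-rationality is immediate from Brauer's theorem. Compact induction is known in many cases, for instance \cite{Fin}, but not in general. We do not use it.

Our second goal is to locate the cuspidal supports of square-integrable representations.

\begin{theorem}\label{thm:B} \textup{(see Theorem \ref{thm:support} and Corollaries \ref{cor:galois} and \ref{cor:support})}\\
Let $\pi$ be square-integrable with $\cc(\pi)$ of finite order. Write its cuspidal support as $(L,\sigma\otimes\chi)$, with $\sigma$ unitary and $\chi\in X_\nr(L)$ positive.
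\begin{enumerate}
\item $\cc(\sigma)$ has finite order and $\chi(L_\sigma)\subset q^{\Z/2}$. In particular, all values of all exponents of $\pi$ are roots of unity times powers of $q^{1/2}$.
\item $\sigma\otimes\chi$ can be realized over a cyclotomic field.
\item For $\gamma\in\Gal(\C/\Q)$, the representation $\pi^\gamma$ is square-integrable and its cuspidal support has the same positive part $\chi$.
\end{enumerate}
\end{theorem}

The square-integrability in (3) is due to Clozel when $\mathrm{char}(F)=0$, and to \cite{KSV} in general. Our proof uses neither limit multiplicities nor close fields. The Galois invariance of the norm of $\chi$ is described as open in \cite[\S 1.2]{Sol3}.

Theorem \ref{thm:B} depends on the parameters $q_\alpha,q_{\alpha*}$ of the affine Hecke algebra attached to a Bernstein block in \cite{Sol1}. These are the positions of the poles of Harish-Chandra's $\mu$-functions.

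\begin{theorem}\label{thm:C} \textup{(see Theorem \ref{thm:param})}\\
For every Bernstein block of $G$ and each of its roots $\alpha$, the numbers $q_\alpha q_{\alpha*}$ and $q_\alpha q_{\alpha*}^{-1}$ are integral powers of $q$.
\end{theorem}

This is part (i) of Lusztig's conjecture \cite{Lus}, as formulated in \cite[Conjecture A]{Sol2}. Solleveld \cite{Sol2} verified the conjecture for most simple groups, leaving open some groups of type $E_7$ and $E_8$ and some quaternionic groups. Ohara \cite{Oha} treated tamely ramified groups when $p$ does not divide the order of the Weyl group. Our proof is uniform.

Two finer expectations are not proved here. One is part (ii) of Lusztig's conjecture, which lists the possible combinations of labels. The other is that in Theorem \ref{thm:B}.(1) the whole of $\chi(L)$ lies in $q^{\Z/2}$.

The paper is organized as follows. Section \ref{sec:prelim} deals with descent and Euler--Poincar\'e pairings. In Section \ref{sec:mu} we prove Theorem \ref{thm:C}, by showing that the parameters are rational, that they are units away from $p$, and that they satisfy a congruence modulo $q-1$. Section \ref{sec:ds} treats square-integrable representations and Section \ref{sec:ell} elliptic ones. A reader who grants \cite[Theorem 1.2]{KSV} can skip Section \ref{sec:mu} and Paragraph \ref{par:support} for the proof of Theorem \ref{thm:A}.

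\section{Preliminaries about descent and Euler--Poincar\'e pairings}\label{sec:prelim}

We fix a $\Q$-valued Haar measure on $G$. Let $\cH_{EG}$ be the Hecke algebra with coefficients in $E$, and $\cH_{EG,K}$ its subalgebra of $K$-bi-invariant functions. The latter is finitely generated \cite{BeDe}. The next lemma is standard, compare \cite[\S II.4]{Vig}.

\begin{lemma}\label{lem:descent}
Let $(\pi,V)$ be irreducible, and suppose that $\pi^\gamma\cong\pi$ for all $\gamma\in\Gal(\C/E)$.
\begin{enumerate}
\item There are an integer $m\ge1$, a division algebra $D$ of dimension $m^2$ over $E$, and an $EG$-representation $W$ with a commuting $D$-action, such that $W\otimes_E\C\cong V^{\oplus m}$.
\item If $\Qab\subset E\subset\OQ$, then $\pi$ can be realized over a number field contained in $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $V^K\ne0$, and let $B_K$ be the image of $\cH_{EG,K}$ in $\End_\C(V^K)$. By Burnside's theorem $B_K$ contains a $\C$-basis of $\End_\C(V^K)$. The trace form is nondegenerate, and by assumption it is $E$-valued on $B_K$. Hence $B_K\otimes_E\C=\End_\C(V^K)$, and $B_K$ is central simple over $E$.

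The image $B$ of $\cH_{EG}$ in $\End_\C(V)$ is the union of the $B_K$. Take a primitive idempotent $\epsilon$ in one $B_K$, and let $m$ be its rank on $V$. Then $W=B\epsilon$ and $D=\epsilon B\epsilon$ have the required properties.

(2) The Brauer group of $E$ is trivial \cite[\S II.3.3]{Ser}, so $m=1$. Finitely many generators of $\cH_{\Q G,K}$ act on $W^K$ by matrices over a number field $E'\subset E$. Since $V^K$ determines $\pi$, part (1) applies to $E'$. The algebra $B_K$ for $E'$ is a matrix algebra, so again $m=1$.
\end{proof}

An element $w\in W_L$ is called elliptic if $\fa_L^w=\fa_G$. The following is a variant of \cite[Lemma 4.6]{KSV}.

\begin{lemma}\label{lem:finite}
Let $\tau$ be an irreducible $L$-representation, fixed by a subgroup $W\subset W_L$ with $\fa_L^W=\fa_G$. If $\cc(\tau)|_{Z(G)}$ has finite order, then so has $\cc(\tau)$.
\end{lemma}
\begin{proof}
For $z\in Z(L)$, some power of $z'=\prod_{w\in W}w(z)$ lies in $Z(G)Z(L)^1$. Hence $\cc(\tau)(z)^{|W|}=\cc(\tau)(z')$ is a root of unity. Now use that $Z(L)$ is finitely generated modulo the compact group $Z(L)^1$.
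\end{proof}

For irreducible $\pi,\pi'$ with the same central character $\omega$, we put
\[
\EP(\pi,\pi')=\sum\nolimits_n(-1)^n\dim\Ext^n_{G,\omega}(\pi,\pi'),
\]
where Ext is taken among representations with central character $\omega$. We extend $\EP$ biadditively.

Let $(\pi,V)$ have level $\le e$. Let $\rho_\cF$ be the twist of $V^{K_{\cF,e}}$ by the orientation character $G_\cF\to\{\pm1\}$. By \cite[Theorem II.3.1]{ScSt}, $V$ has a finite resolution whose term of degree $d$ is $\bigoplus\ind_{G_\cF}^G\rho_\cF$, where $\cF$ runs through representatives of the finitely many $G$-orbits of $d$-dimensional facets. As $G_\cF/Z(G)$ is compact, these terms are projective in our category. Therefore
\begin{equation}\label{eq:SS}
\EP(\pi,\pi')=\sum\nolimits_{\cF \bmod G}(-1)^{\dim\cF}\dim\Hom_{G_\cF}(\rho_\cF,\pi').
\end{equation}

Let $\delta$ be an essentially square-integrable $L$-representation such that $|\cc(\delta)|$ extends to a positive character of $G$. We recall from \cite[\S2]{Ar}, see also \cite[\S4.2]{KSV}, that $I_P^G(\delta)$ is semisimple. Its irreducible summands $\pi_\kappa$ are indexed by those irreducible representations $\kappa$ of a finite central extension $\tilde R_\delta$ of the R-group $R_\delta\subset W_L$ on which the kernel acts by a given character. The group $R_\delta$ fixes $\delta$. The elliptic $G$-representations are the virtual representations $\sum_\kappa\tr\kappa(\tilde r)\,\pi_\kappa$, with $\tilde r\in\tilde R_\delta$ above an elliptic element.

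\begin{theorem}\label{thm:EP} \textup{\cite{Ar,Mey,OpSo}}
\begin{enumerate}
\item For essentially square-integrable $\pi,\pi'$ with the same central character, $\EP(\pi,\pi')$ is $1$ if $\pi\cong\pi'$, and $0$ otherwise.
\item Let $x$ be an integral combination of the $\pi_\kappa$. If $R_\delta$ has no elliptic elements, then $\EP(x,x)=0$.
\item If $\EP(x,x)=0$, then $x$ is a complex combination of representations $I_Q^G(\tau)$. Here $Q$ is a proper parabolic subgroup with Levi factor $M\supset L$, and $\tau$ is an irreducible summand of $I^M_{P\cap M}(\delta)$.
\end{enumerate}
\end{theorem}
\begin{proof}
We only have to pass to a fixed central character. After a twist, all representations are tempered. By \cite[Theorems 2 and 3]{OpSo}, valid in any characteristic, $\Ext_G^*$ vanishes between irreducible tempered representations that are not summands of the same $I_P^G(\delta)$, and
\begin{equation}\label{eq:Ext}
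\Ext^n_G(\pi_\kappa,\pi_{\kappa'})\cong\big(\Hom_\C(\kappa',\kappa)\otimes_\R{\textstyle\bigwedge^n}\fa_L\big)^{\tilde R_\delta}.
\end{equation}
(In \cite{OpSo} this is stated with the quotient of $\fa_L$ by a reflection group, for which $R_\delta$ stabilizes a chamber. Differentiating the quotient map at an $R_\delta$-fixed regular point shows that the two $R_\delta$-representations are isomorphic.)

Write $Z(G)=Z(G)^1\times\Z^d$. Then $G'=G^1\times\Z^d$ is normal of finite index in $G$, and $\Ext^*_{G'}=\Ext^*_{G',\omega}\otimes H^*(\Z^d,\C)$. Taking $G/G'$-invariants gives $\Ext_G^*\cong\Ext^*_{G,\omega}\otimes\bigwedge^*\fa_G$. So for $\Ext^*_{G,\omega}$ the dimensions are given by \eqref{eq:Ext} with $\fa_L/\fa_G$ in place of $\fa_L$. This proves (1). For $x=\sum n_\kappa\pi_\kappa$ and $\theta=\sum n_\kappa\tr\kappa$ it gives
\[
\EP(x,x)=|\tilde R_\delta|^{-1}\sum\nolimits_{r\in\tilde R_\delta}\det(1-r\mid\fa_L/\fa_G)\,|\theta(r)|^2 .
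\]
The determinant is positive for elliptic $r$ and zero otherwise. Hence $\EP(x,x)=0$ if and only if $\theta$ vanishes on the elliptic elements, which proves (2). By \cite[\S2]{Ar}, such a $\theta$ is a combination of characters induced from the R-groups of proper Levi subgroups $M\supset L$, and this induction corresponds to $I_Q^G$. That is (3).
\end{proof}

\section{The poles of $\mu$-functions}\label{sec:mu}

\subsection{Silberger's formula} \

Let $P=LU$ and $\bar P=L\bar U$ be opposite parabolic subgroups, and let $\sigma$ be an irreducible cuspidal $L$-representation. The operator $J_{\bar P|P}(\sigma\otimes\chi)$ is given by
\[
(J_{\bar P|P}f)(g)=\int_{\bar U}f(\bar ug)\,d\bar u .
\]
It depends rationally on $\chi\in X_\nr(L)$, and $J_{P|\bar P}J_{\bar P|P}$ is a scalar $j_{G,L}(\sigma\otimes\chi)$ \cite[\S IV]{Wal}. The function $\mu=\mu_{G,L}$ is a positive multiple of $j_{G,L}^{-1}$. We always use Haar measures on $U$ and $\bar U$ that come from invariant $F$-rational forms of top degree. They are unique up to powers of $q$.

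From now on in this section, $L$ is a maximal proper Levi subgroup. Let $h$ be a generator of $(L_\sigma\cap G^1)/L^1\cong\Z$.

\begin{theorem}\label{thm:Sil} \textup{\cite[\S5.4]{Sil1}, \cite[Theorem 1.6]{Sil2}, see also \cite[\S1]{Hei2}}
\begin{enumerate}
\item Every pole of $J_{\bar P|P}$ on $X_\nr(L)\sigma$ is a zero of $\mu$. If $\mu(\sigma)=0$, then $W_L$ has order two and fixes $\sigma$.
\item Either $\mu$ is constant on $X_\nr(L)\sigma$, or it has a zero at a unitary point. If $\sigma$ is unitary and $\mu(\sigma)=0$, there are real numbers $a>1$, $b\ge1$ and $c>0$ such that, with $X=\chi(h)$,
\begin{equation}\label{eq:mu}
\mu(\sigma\otimes\chi)=\frac{c\,(1-X^2)^2}{(1-aX)(1-a^{-1}X)(1+bX)(1+b^{-1}X)} .
\end{equation}
\item $I_P^G(\sigma\otimes\chi)$ has an essentially square-integrable subquotient if and only if $\sigma\otimes\chi$ is a pole of $\mu$. In that case it has length two, and exactly one subquotient is essentially square-integrable.
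\end{enumerate}
\end{theorem}

The right hand side of \eqref{eq:mu} is invariant under $X\mapsto X^{-1}$. By definition, the parameters $q_\alpha,q_{\alpha*}$ in \cite{Sol1,Sol2} are the numbers $a,b$ for the Levi subgroup generated by $L$ and the root groups of $\pm\alpha$. So Theorem \ref{thm:C} is the following statement.

\begin{theorem}\label{thm:param}
In \eqref{eq:mu}, both $s:=ab$ and $t:=a/b$ lie in $q^\Z$.
\end{theorem}

The proof takes up the rest of this section. As in \cite[\S2]{Sol2}, we first reduce to semisimple groups. Let $G'$ be the group of $F$-points of the derived group, and $L'=L\cap G'$. By \cite{Sil3}, $\sigma|_{L'}$ is a finite direct sum of irreducible representations. Let $\sigma'$ be one of them. The intertwining integrals for $G$ and $G'$ are the same, so $j_{G,L}(\sigma\otimes\chi)=j_{G',L'}(\sigma'\otimes\chi|_{L'})$.

Denote the data for $\sigma'$ by primes. We may assume that $h$ and $h'$ are both positive in $(L\cap G^1)/L^1\cong\Z$. Comparing the zeros and poles in \eqref{eq:mu} leaves three possibilities:
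\begin{itemize}
\item $h'=h$ and $(a',b')=(a,b)$;
\item $h'=h^2$, $a=b$ and $(a',b')=(a^2,1)$;
\item the previous case with $G$ and $G'$ exchanged.
\end{itemize}
In each case the theorem for $G'$ implies the theorem for $G$.

So we assume that $G$ is semisimple. Then $\cc(\sigma)$ has finite order by Lemma \ref{lem:finite}, and $X$ identifies $X_\nr(L)\sigma$ with $\C^\times$. We write $\sigma_X$ for the point with coordinate $X$. The irreducible subquotients of $r_P^GI_P^G(\sigma_X)$ are $\sigma_X$ and $\sigma_{1/X}$.

Fix $z\in A_L$ that strictly contracts $U$. We choose the generator $h$ such that $z\in h^kL^1$ with $k>0$. Then $\cc(\sigma_X)(z)=\cc(\sigma)(z)X^k$.

\subsection{The parameters are rational} \

We need the following result about $K_0$. It is due to Dat \cite{Dat1}. Bartels and L\"uck proved it for every $F$, and even integrally.

\begin{theorem}\label{thm:K0} \textup{\cite{Dat1}, \cite[Corollary 1.2]{BaLu}}\\
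The space $K_0(\cH_{\C G})\otimes\Q$ is spanned by the classes of the $\ind_J^G\rho$, with $J\subset G$ compact open and $\rho$ finite dimensional.
\end{theorem}

The trace $f\mapsto f(1)$ induces a homomorphism on $K_0(\cH_{\C G})$, which sends $\ind_J^G\rho$ to $\dim\rho/\mathrm{vol}(J)$. Hence $f(1)\in\Q$ for every idempotent $f\in\cH_{\C G}$.

\begin{proposition}\label{prop:rational}
The numbers $s$ and $t$ are rational.
\end{proposition}
\begin{proof}
The Bernstein block of $(L,\sigma)$ contains one square-integrable representation $\pi_1$ for the poles $a^{\pm1}$. If $b>1$ it contains one more, $\pi_2$, for the poles $-b^{\pm1}$. By Casselman's criterion, $r_P^G\pi_1=\sigma_{1/a}$ and $r_P^G\pi_2=\sigma_{-1/b}$. Their formal degrees $d_1,d_2$ are rational \cite{Mey}, see \cite[Theorem 3.8]{KSV}. If $b=1$ we put $d_2=0$.

We rescale $c$ so that the Plancherel formula \cite[\S VIII.1]{Wal}, for $f$ in this block of $\cH_{\C G}$, reads
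\begin{equation}\label{eq:Pl}
f(1)=\int_{|X|=1}\tr I_P^G(\sigma_X)(f)\,\mu(\sigma_X)\frac{dX}{2\pi iX}+d_1\tr\pi_1(f)+d_2\tr\pi_2(f).
\end{equation}
The residues of $\mu(\sigma_X)\,dX/X$ at $0$, $1/a$ and $-1/b$ are, in this order,
\begin{equation}\label{eq:res}
c,\qquad R_1=-c\Big(1-\frac1{s+1}-\frac1{t+1}\Big),\qquad R_2=-c\Big(\frac1{t+1}-\frac1{s+1}\Big).
\end{equation}

Take a compact open subgroup $K$ with an Iwahori factorization, such that $\sigma^{K\cap L}\ne0$. Let $f_0$ be the component of the idempotent $e_K$ in our block. It is a compactly supported idempotent. Let $f_n$ be the component of $e_Kz^ne_K$. Then $f_n(1)=f_0(z^{-n})$ vanishes for large $n$.

For large $n$ and admissible $\pi$, the trace of $e_Kz^ne_K$ on $\pi$ equals the trace of $z^n$ on the $K\cap L$-invariants of the unnormalized Jacquet module \cite[\S4.1]{Cas}. We apply \eqref{eq:Pl} to $f_n$ and divide by $(\delta_P^{1/2}\cc(\sigma))(z^n)\dim\sigma^{K\cap L}$. With the symmetry $X\mapsto X^{-1}$ this gives
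\begin{align*}
0&=\int_{|X|=1}(X^{kn}+X^{-kn})\mu(\sigma_X)\frac{dX}{2\pi iX}+d_1a^{-kn}+d_2(-b)^{-kn}\\
&=(2R_1+d_1)\,a^{-kn}+(2R_2+d_2)(-b)^{-kn}.
\end{align*}
If $a^k\ne(-b)^k$, then $R_i=-d_i/2$. Otherwise $t=1$, and $R_1=R_2=-(d_1+d_2)/4$. In both cases $R_1,R_2\in\Q$.

Next we apply \eqref{eq:Pl} to $f_0$. The value $f_0(1)$ is rational, and all the traces are integers. The trace on $I_P^G(\sigma_X)$ is positive and independent of $X$. Hence the integral of $\mu$, which equals $c+R_1+R_2$, is rational. So $c\in\Q$, and \eqref{eq:res} shows that $s,t\in\Q$.
\end{proof}

\subsection{The parameters are units away from $p$} \

Fix a prime $\ell\ne p$ and an isomorphism $\C\cong\OQ_\ell$. Let $\cO\subset\C$ correspond to $\overline\Z_\ell$. A representation is called integral if it has an admissible invariant $\cO$-lattice.

\begin{theorem}\label{thm:DHKM} \textup{\cite[Corollary 1.6]{DHKM}}\\
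An irreducible $\OQ_\ell G$-representation is integral if and only if its cuspidal support is integral.
\end{theorem}

The next argument is an $\ell$-adic form of Casselman's criterion, an idea that goes back to Dat \cite{Dat2}.

\begin{proposition}\label{prop:unit}
The numbers $a$ and $b$ lie in $\cO^\times$.
\end{proposition}
\begin{proof}
Let $x$ be a pole of $\mu$. We must show that $x\in\cO^\times$, and we may assume that $x\in\cO$. Let $(\pi,V)$ be the irreducible subquotient of $I_P^G(\sigma_x)$ with $r_P^G\pi=\sigma_x$. Since $P$ is conjugate to $\bar P$, it is the only proper standard parabolic subgroup along which $\pi$ has a nonzero Jacquet module.

We apply the Cartan decomposition and Casselman's asymptotics \cite[Theorem 4.3.3]{Cas} to a matrix coefficient of $\pi$. They show that it is supported in $\bigcup_{n\ge0}Cz^nC$, for a compact set $C$. They also show that its values lie in finitely many progressions $(c'\lambda^n)_{n\ge0}$, where
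\[
\lambda=(\delta_P^{1/2}\cc(\sigma))(z)\,x^k\in\cO .
\]
So the matrix coefficients of $\pi$ are $\ell$-adically bounded.

As Hecke algebras are finitely generated, $\pi$ has a model $V_E$ over a finite extension $E$ of $\Q_\ell$. Let $\Lambda$ be the span of the $G$-orbit of a nonzero vector of $V_E$, over the integers of $E$. For every compact open $K$, each linear form on the finite dimensional space $V_E^K$ is bounded on $\Lambda^K$. So $\Lambda$ is admissible and $\pi$ is integral. By Theorem \ref{thm:DHKM} also $\sigma_x$ is integral. Hence $\cc(\sigma_x)(z)\in\cO^\times$ and $x\in\cO^\times$.
\end{proof}

\subsection{A congruence modulo $q-1$} \

In this paragraph we localize the intertwining integrals at the fixed points of a cyclic group of order $q-1$. This is a form of Smith theory, which was used for Hecke algebras by Treumann and Venkatesh \cite{TrVe}. Intertwining operators with integral coefficients are studied in \cite{Dat2,MoTr}.

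To allow induction, we weaken our assumptions until the end of the proof of Proposition \ref{prop:cong}. We only require that $L$ is a Levi subgroup of a reductive group $G$ with $\dim A_L=1$, and that $\sigma$ is irreducible cuspidal with $\cc(\sigma)$ of finite order. Let $\nu:L/L^1\to\Z$ be an isomorphism such that $\delta_P=q^{-k'\nu}$ with $k'\ge0$. For $y\in\C^\times$ put $\chi_y=y^\nu$. We write $n=q-1$.

Suppose that $L\ne G$. The image of $A_L$ in the adjoint group is a copy of $\mathbb G_m$. It acts faithfully on $\mathcal G$ and trivially on $L$, and we may assume that its weights on $U$ are positive. For $d\mid n$, let $C_d\subset\mathbb G_m(F)$ be the cyclic subgroup of order $d$. The connected fixed point group $\mathcal G_d$ of $C_d$ is reductive \cite[A.8.12]{CGP}. Its group of $F$-points $G_d$ has opposite parabolic subgroups $P_d=LU_d$ and $L\bar U_d$, where $U_d=U^{C_d}$ and $\bar U_d=\bar U^{C_d}$. We have $G_1=G$, and $\dim G_d<\dim G$ for $d>1$.

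Let $\varphi$ be Euler's function. The following lemma holds for $\bar U$ as well.

\begin{lemma}\label{lem:count}
Let $m\mid n$ and let $\Lambda$ be a $\Z[1/p]$-module. For each $d\mid m$, let $\psi_d\in C_c^\infty(U_d,\Lambda)$ be $C_m$-invariant. Denote the order of the stabilizer of $u\in U$ in $C_m$ by $m(u)$. If
\[
\sum\nolimits_{d\mid m(u)}\varphi(d)\psi_d(u)\in m(u)\Lambda\qquad\text{for all }u\in U,
\]
then $\sum_{d\mid m}\varphi(d)\int_{U_d}\psi_d\in m\Lambda$.
\end{lemma}
\begin{proof}
The coordinate ring of $U$ is positively graded and smooth, so it is a polynomial ring on homogeneous generators. In these coordinates $U_d$ is a coordinate subspace, and the additive Haar measure on it comes from an invariant form. Let $U'$ be the set of points all of whose coordinates have valuation at least $r$, for a large integer $r$. Then $U'$ is a $C_n$-stable open pro-$p$ subgroup, and each $\psi_d$ is right invariant under $U'\cap U_d$. The volume of $U'\cap U_d$ is a power of $q$, so it is $1$ modulo $m$.

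The order of $C_m$ is prime to $p$. Hence every coset $x\in U/U'$ contains a point $u_x$ that is fixed by the stabilizer of $x$. That stabilizer has order $m(u_x)$. The coset $x$ meets $U_d$ if and only if $d\mid m(u_x)$, and then $x\cap U_d=u_x(U'\cap U_d)$. So modulo $m\Lambda$
\[
\sum_{d\mid m}\varphi(d)\int_{U_d}\psi_d\equiv\sum_{x\in U/U'}\ \sum_{d\mid m(u_x)}\varphi(d)\psi_d(u_x).
\]
The inner sum lies in $m(u_x)\Lambda$. It is constant on the $C_m$-orbit of $x$, which has $m/m(u_x)$ elements.
\end{proof}

\begin{proposition}\label{prop:cong}
The Laurent expansion of $j_{G,L}(\sigma\otimes\chi_y)$ at $y=\infty$ lies in $1+n\,\cO((y^{-1}))$.
\end{proposition}
\begin{proof}
We use induction on $\dim G$. If $G=L$, then $j_{G,L}=1$. Let $G\ne L$ and put
\[
j_d(y)=j_{G_d,L}\big(\sigma\otimes\chi_y\delta_{P_d}^{-1/2}\big).
\]
The twist multiplies $y$ by a unit of $\cO$, which does not affect the assertion. So $j_d\equiv1$ modulo $n$ for $d>1$, by induction. Since $\sum_{d\mid n}\varphi(d)=n$, it suffices to prove that
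\begin{equation}\label{eq:goal}
\sum\nolimits_{d\mid n}\varphi(d)\,j_d\in n\,\cO((y^{-1})).
\end{equation}

A matrix coefficient of $\sigma$ takes only finitely many values. After translating and scaling, we find $v\in V_\sigma$ and $\tilde v\in\tilde V_\sigma$ with $\tilde v(v)=1$ and $\tilde v(\sigma(L)v)\subset\cO$. Let $\Lambda$ be the $\cO$-span of $\sigma(L)v$. Choose a $C_n$-stable compact open subgroup $\bar U'\subset\bar U$. Define $f:G\to\Lambda[y^{\pm1}]$, with support $P\bar U'$, by
\[
f(lu\bar u)=y^{\nu(l)}\sigma(l)v\qquad(l\in L,\ u\in U,\ \bar u\in\bar U').
\]
This function is $C_n$-invariant. Its restriction to $G_d$ is a regular family of vectors in $I_{P_d}^{G_d}(\sigma\otimes\chi_y\delta_{P_d}^{-1/2})$.

Let $l(\bar u)$ be the $L$-part of $\bar u$ in an Iwasawa decomposition. Then $\nu(l(\bar u))\to+\infty$ as $\bar u\to\infty$ in $\bar U_d$ \cite[\S II.3]{Wal}. So for $g\in G_d$, each coefficient of $\bar u\mapsto f(\bar ug)$ is compactly supported on $\bar U_d$, and only finitely many negative powers of $y$ occur. Thus
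\[
(J_df)(g):=\int_{\bar U_d}f(\bar ug)\,d\bar u\ \in\ \Lambda((y)).
\]
This series is the expansion at $y=0$ of the rational intertwining operator.

By Theorem \ref{thm:Sil}.(1) and Lemma \ref{lem:finite}, the poles of that operator are roots of unity times powers of $q^{1/2}$. So there is a monic $D\in\cO[y]$ with $D(0)\in\cO^\times$ that clears the poles of all the $J_df$. Then $F_d:=D\cdot J_df$ is a smooth $C_n$-invariant function $G_d\to\Lambda[y^{\pm1}]$.

Let $u\in U$ have stabilizer $C_m$ in $C_n$. The function $\bar u\mapsto f(\bar uu)$ on $\bar U$ is $C_m$-invariant. Its restrictions to the $\bar U_d$ satisfy the hypothesis of Lemma \ref{lem:count}, coefficient by coefficient, because $\sum_{d\mid m'}\varphi(d)=m'$ for every $m'$. We multiply the conclusion by $D$ and obtain
\begin{equation}\label{eq:first}
\sum\nolimits_{d\mid m}\varphi(d)F_d(u)\in m\Lambda[y^{\pm1}].
\end{equation}

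Now $F_d$ is a regular family of vectors in the representation induced from $L\bar U_d$. As before, but with $y^{-1}$ in place of $y$, each coefficient of $F_d|_{U_d}$ is compactly supported, and
\[
\int_{U_d}F_d(u)\,du=D\,j_d\,f(1)=D\,j_d\,v\qquad\text{in }\Lambda((y^{-1})).
\]
By \eqref{eq:first}, Lemma \ref{lem:count} applies to the $F_d$ and the group $C_n$. It yields
\[
D\sum\nolimits_{d\mid n}\varphi(d)j_d\,v\in n\Lambda((y^{-1})).
\]
We apply $\tilde v$ and divide by $D$, which is a unit in $\cO((y^{-1}))$. This gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:param}]
By Proposition \ref{prop:rational}, and Proposition \ref{prop:unit} for all $\ell\ne p$, both $s$ and $t$ lie in $p^\Z$.

Take a prime $\ell\mid n$. Put $A=a+a^{-1}$ and $B=b+b^{-1}$. By \eqref{eq:mu}, $j_{G,L}$ is a constant multiple of
\[
\frac{1+(B-A)X+(2-AB)X^2+(B-A)X^3+X^4}{(1-X^2)^2},
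\]
where we may take $X$ to be a negative power of $y$. By Proposition \ref{prop:cong} the constant lies in $1+n\cO$, so it is a unit. The same proposition then gives $A-B\in n\cO$ and $AB-4\in n\cO$.

Put $S=(s-1)^2/s$ and $T=(t-1)^2/t$. A direct computation shows that
\[
S+T=AB-4,\qquad ST=(A-B)^2 .
\]
So $S/n$ and $T/n$ are the roots of a monic polynomial over $\cO$, and they lie in $\cO$.

Write $q=p^f$, and let $p^{\pm r}$ with $r\ge0$ be $s$ or $t$. Varying $\ell$, we have shown that $p^f-1$ divides $(p^r-1)^2$. Then it also divides $(p^g-1)^2$, where $g=\gcd(f,r)$. If $g<f$, then $2g\le f$ and $0<(p^g-1)^2<p^f-1$, which is impossible. Hence $f\mid r$.
\end{proof}

\section{Essentially square-integrable representations}\label{sec:ds}

\subsection{Cuspidal supports and the Galois action}\label{par:support} \

Let $L$ be any Levi subgroup of $G$, and $\sigma$ a unitary irreducible cuspidal $L$-representation. A reduced root $\alpha$ of $(G,A_L)$ determines a Levi subgroup $L_\alpha$ in which $L$ is maximal. The function $\mu_{G,L}$ is the product of the $\mu_{L_\alpha,L}$ over the positive $\alpha$ \cite[Lemme V.2.1]{Wal}.

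Let $\Phi_\sigma$ be the set of $\alpha$ with $\mu_{L_\alpha,L}(\sigma)=0$. For $\alpha\in\Phi_\sigma$, Theorem \ref{thm:Sil} provides $h_\alpha,a_\alpha,b_\alpha$ and a reflection $w_\alpha\in W_L$ that fixes $\sigma$. We choose the signs such that $h_\alpha$ is a positive multiple of the coroot of $\alpha$. By \cite[Proposition 3.5]{Sol1} the $h_\alpha$ form a root system with reflections $w_\alpha$. The function $\alpha\mapsto a_\alpha$ is invariant under its Weyl group.

Let $\chi\in X_\nr(L)$ be positive. By \eqref{eq:mu}, the factors with $\alpha\notin\Phi_\sigma$ are regular and nonzero at $\sigma\otimes\chi$. Hence the order of the pole of $\mu_{G,L}$ at $\sigma\otimes\chi$ is
\[
i(\chi)=\#\{\alpha\in\Phi_\sigma:\chi(h_\alpha)=a_\alpha\}-\#\{\alpha\in\Phi_\sigma:\chi(h_\alpha)=1\}.
\]
We use two results about such points.

\begin{theorem}\label{thm:residual}
\begin{enumerate}
\item \textup{\cite[Corollaire 8.7]{Hei1}} If $I_P^G(\sigma\otimes\chi)$ has a square-integrable subquotient, then $i(\chi)=\dim\fa_L/\fa_G$.
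\item \textup{\cite[\S3]{HeOp}, \cite[Appendix A]{Opd}} Let $\Sigma\subset\fa$ be a reduced root system, $k:\Sigma\to\R_{>0}$ a $W(\Sigma)$-invariant function, and $\xi\in\fa^*$. Then
\[
\#\{h\in\Sigma:\xi(h)=k(h)\}-\#\{h\in\Sigma:\xi(h)=0\}\le\mathrm{rank}\,\Sigma .
\]
If the left hand side equals $\dim\fa$, then $-\xi\in W(\Sigma)\xi$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:support}
Let $\pi$ be square-integrable, with cuspidal support $(L,\sigma\otimes\chi)$, where $\sigma$ is unitary and $\chi$ is positive. Then $\chi(L_\sigma)\subset q^{\Z/2}$. If $\cc(\pi)$ has finite order, then so has $\cc(\sigma)$, and the exponents of $\pi$ take values that are roots of unity times powers of $q^{1/2}$.
\end{theorem}
\begin{proof}
As $\cc(\pi)$ is unitary, $\chi$ is trivial on $Z(G)$. So $\xi=\log_q\chi$ is a linear form on $\fa=\fa_L/\fa_G$. Let $\Phi'$ be the set of $\alpha\in\Phi_\sigma$ with $\chi(h_\alpha)\in\{1,a_\alpha,a_\alpha^{-1}\}$, and let $W'$ be generated by the $w_\alpha$ with $\alpha\in\Phi'$. The $W'$-translates of these $h_\alpha$ form a root system $\Sigma$ with Weyl group $W'$. It contains every root counted in $i(\chi)$. By Theorem \ref{thm:residual} with $k(h_\alpha)=\log_qa_\alpha$, the system $\Sigma$ spans $\fa$ and
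\begin{equation}\label{eq:minus}
\chi^{-1}\in W'\chi .
\end{equation}

Let $Y$ be the group of positive unramified characters of $L$ that map $L_\sigma$ into $q^\Z$. It is $W'$-stable. We claim that $w_\alpha(\chi)\chi^{-1}\in Y$ for all $\alpha\in\Phi'$.

For $x\in L_\sigma$, the element $w_\alpha(x)x^{-1}$ lies in $L_\sigma\cap L_\alpha^1$. So it equals $h_\alpha^m$ modulo $L^1$, for some $m\in\Z$. It suffices to show that $a_\alpha^m\in q^\Z$. If $b_\alpha=1$, then $a_\alpha\in q^\Z$ by Theorem \ref{thm:param}.

Suppose that $b_\alpha>1$. Take a unitary $\eta\in X_\nr(L)$ with $\eta(h_\alpha)=-1$. By \eqref{eq:mu}, $\mu_{L_\alpha,L}(\sigma\otimes\eta)=0$. So $w_\alpha$ fixes both $\sigma$ and $\sigma\otimes\eta$, and $w_\alpha(\eta)\eta^{-1}$ is trivial on $L_\sigma$. Its value at $x$ is $(-1)^m$, so $m$ is even. Finally $a_\alpha^2=(a_\alpha b_\alpha)(a_\alpha/b_\alpha)\in q^\Z$ by Theorem \ref{thm:param}. This proves the claim.

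Thus $W'$ fixes the class of $\chi$ modulo $Y$, and \eqref{eq:minus} gives $\chi^2\in Y$.

The group $W'$ fixes $\sigma$, and $\fa_L^{W'}=\fa_G$. So Lemma \ref{lem:finite} gives the assertion about $\cc(\sigma)$. Every exponent of $\pi$ is a restriction of a conjugate of $\cc(\sigma\otimes\chi)$, and $Z(L)\subset L_\sigma$. This gives the last assertion.
\end{proof}

\begin{corollary}\label{cor:galois}
Let $\gamma\in\Gal(\C/\Q)$.
\begin{enumerate}
\item If $\pi$ is square-integrable and $\cc(\pi)$ has finite order, then $\pi^\gamma$ is square-integrable, and the cuspidal supports of $\pi$ and $\pi^\gamma$ have the same positive part.
\item \textup{\cite[Theorem 1.2.(1)]{KSV}} If $\pi$ is essentially square-integrable, then so is $\pi^\gamma$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Normalized Jacquet functors commute with $\gamma$, up to a character with values $\pm1$. By Theorem \ref{thm:support}, $\gamma$ preserves the absolute values of the exponents of $\pi$. So $\pi^\gamma$ satisfies Casselman's criterion for square-integrability \cite[Theorem 4.4.6]{Cas}. Further $\sigma^\gamma$ is unitary, because it is cuspidal with central character of finite order. As a power of $\chi$ is $\Q$-valued, $\chi^\gamma\chi^{-1}$ has finite order.

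(2) By \cite[Lemma 2.7]{KSV}, an unramified twist of $\pi$ is as in (1).
\end{proof}

\subsection{Fields of definition}

\begin{theorem}\label{thm:fields}
Let $(\pi,V)$ be essentially square-integrable of level $\le e$.
\begin{enumerate}
\item $\pi$ can be realized over a subfield $E\subset\C$ if and only if, for every facet $\cF$, the $G_\cF$-representation $V^{K_{\cF,e}}$ can be realized over $E$.
\item If $\cc(\pi)$ has finite order, then $\pi$ can be realized over $\Q(\zeta_N)$, with $N$ as in Theorem \ref{thm:A}.(1).
\item If $Z(G)$ is compact, there is an integer $N_G$ such that all square-integrable $G$-representations can be realized over $\bigcup_r\Q(\zeta_{N_Gp^r})$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The condition is necessary, because taking $K_{\cF,e}$-invariants commutes with extension of scalars. Conversely, assume that it holds. Then each $\rho_\cF$ in \eqref{eq:SS} has a model $\rho_{\cF,E}$ over $E$, and $\cc(\pi)$ is $E$-valued.

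Let $\gamma\in\Gal(\C/E)$. Then $\pi^\gamma$ has the same central character as $\pi$, and $\rho_\cF^\gamma\cong\rho_\cF$. By \eqref{eq:SS} and Theorem \ref{thm:EP}.(1),
\[
\EP(\pi^\gamma,\pi)=\EP(\pi,\pi)=1 .
\]
By Corollary \ref{cor:galois}.(2), $\pi^\gamma$ is essentially square-integrable. So Theorem \ref{thm:EP}.(1) shows that $\pi^\gamma\cong\pi$.

Now let $m,D,W$ be as in Lemma \ref{lem:descent}.(1). The space $\Hom_{EG_\cF}(\rho_{\cF,E},W)$ is a $D$-module, so its $E$-dimension is divisible by $m^2$. That dimension equals $m\dim\Hom_{G_\cF}(\rho_\cF,V)$. Hence $m$ divides every term in \eqref{eq:SS} for $\pi'=\pi$. So $m$ divides $\EP(\pi,\pi)=1$, and $W$ is a model of $\pi$ over $E$.

(2) The group $G_\cF$ acts on $V^{K_{\cF,e}}$ through the finite group $G_\cF/K_{\cF,e}\ker\cc(\pi)$. By Brauer's theorem, every representation of a finite group whose exponent divides $N$ can be realized over $\Q(\zeta_N)$. Now apply (1).

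(3) The groups $G_\cF$ are compact and the $K_{\cF,e}$ are pro-$p$. So the part of $[G_\cF:K_{\cF,e}]$ prime to $p$ does not depend on $e$. Apply (2).
\end{proof}

The next result completes the proof of Theorem \ref{thm:B}.

\begin{corollary}\label{cor:support}
Let $\pi$ be square-integrable with $\cc(\pi)$ of finite order. Then its cuspidal support can be realized over a cyclotomic field.
\end{corollary}
\begin{proof}
Let $\sigma$ and $\chi$ be as in Theorem \ref{thm:support}, and let $\gamma\in\Gal(\C/\Qab)$. Theorem \ref{thm:fields}.(2) for $L$ gives $\sigma^\gamma\cong\sigma$. Since $\gamma$ fixes $\sqrt q$, the character $\chi^\gamma\chi^{-1}$ is trivial on $L_\sigma$. Hence $(\sigma\otimes\chi)^\gamma\cong\sigma\otimes\chi$, and Lemma \ref{lem:descent}.(2) applies.
\end{proof}

\section{Elliptic representations}\label{sec:ell}

In this section $E$ is a field with $\Qab\subset E\subset\OQ$. Normalized parabolic induction is defined over $E$. The point to prove is that $\Gal(\C/E)$ fixes each summand of a representation induced from a square-integrable one.

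\begin{theorem}\label{thm:tempered}
Let $\delta$ be a square-integrable $L$-representation with $\cc(\delta)$ of finite order. Let $\chi\in X_\nr(L)$ be $E$-valued, and suppose that $|\chi|$ extends to a positive character of $G$. Then every irreducible summand $\pi$ of $I_P^G(\delta\otimes\chi)$ can be realized over a number field contained in $E$.
\end{theorem}
\begin{proof}
Let $\gamma\in\Gal(\C/E)$. By Lemma \ref{lem:descent}.(2) it suffices to show that $\pi^\gamma\cong\pi$. We use induction on $\dim G$. By Theorem \ref{thm:fields}.(2), $\gamma$ fixes $\delta\otimes\chi$, which settles the case $G=L$. In general it follows that $\gamma$ permutes the summands of $I_P^G(\delta\otimes\chi)$. We claim that the virtual representation $x=\pi^\gamma-\pi$ satisfies $\EP(x,x)=0$.

By Theorem \ref{thm:EP}.(2), we may assume that $R_{\delta\otimes\chi}$ contains an elliptic element. Choose $\chi_G\in X_\nr(G)$ such that $\pi_0=\pi\otimes\chi_G^{-1}$ has a central character of finite order. By Lemma \ref{lem:finite}, also $\cc(\delta\otimes\chi\chi_G^{-1})$ has finite order. Hence $\chi\chi_G^{-1}$ has finite order on $L$. As $G=LG^1$, it follows that $\chi_G$ is $E$-valued. Thus $x=(\pi_0^\gamma-\pi_0)\otimes\chi_G$.

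The representations $\rho_\cF$ of $\pi_0$ factor through finite groups, so they are fixed by $\gamma$. By \eqref{eq:SS}, $\EP(\pi_0^\gamma,\cdot)=\EP(\pi_0,\cdot)$. This proves the claim.

By Theorem \ref{thm:EP}.(3), $x$ is a combination of representations $I_Q^G(\tau)$, where $\tau$ is a summand of $I_{P\cap M}^M(\delta\otimes\chi)$ and $M\ne G$. By induction $\gamma$ fixes all these $\tau$. Let $\gamma$ act $\C$-linearly on the complexified Grothendieck group, by permuting the irreducible representations. Then $x^\gamma=x$, that is,
\[
\pi^{\gamma^2}+\pi=2\pi^\gamma .
\]
Irreducible representations are linearly independent, so $\pi^\gamma\cong\pi$.
\end{proof}

As in \cite{KSV}, we say that a virtual representation can be realized over a field if its irreducible constituents can, and its coefficients lie in that field. The next result completes the proof of Theorem \ref{thm:A}.

\begin{corollary}\label{cor:elliptic}
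Every elliptic $G$-representation whose central character has finite order can be realized over a cyclotomic field.
\end{corollary}
\begin{proof}
Write it as $\sum_\kappa\tr\kappa(\tilde r)\,\pi_\kappa$, where the $\pi_\kappa$ are the summands of $I_P^G(\delta)$ and $\delta$ is essentially square-integrable. The elliptic element below $\tilde r$ fixes $\delta$, so $\cc(\delta)$ has finite order by Lemma \ref{lem:finite}. Apply Theorem \ref{thm:tempered} with $\chi=1$ and $E=\Qab$. The coefficients $\tr\kappa(\tilde r)$ are character values of a finite group.
\end{proof}

Finally, let $\pi$ be any irreducible $G$-representation. By the Langlands classification it is the unique irreducible quotient of a standard module $I_Q^G(\tau)$, with $\tau$ an essentially tempered representation of the Levi factor $M$ of $Q$. In turn, $\tau$ is a summand of a representation induced from some $\delta\otimes\chi$. Here $\delta$ is a square-integrable representation of a Levi subgroup $L\subset M$ with $\cc(\delta)$ of finite order, $\chi\in X_\nr(L)$, and $|\chi|$ extends to $M$.

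\begin{corollary}\label{cor:all}
If $\chi$ takes algebraic values, then $\pi$ can be realized over the field generated by these values and a root of unity.
\end{corollary}
\begin{proof}
Let $E$ be generated by $\Qab$ and the values of $\chi$. By Theorem \ref{thm:tempered}, $\Gal(\C/E)$ fixes $\tau$. Hence it fixes $I_Q^G(\tau)$ and its unique irreducible quotient. Apply Lemma \ref{lem:descent}.(2).
\end{proof}

\end{document}
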